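# Hop-Constrained Oblivious Routing: Optimal Congestion and a Quadratic Law for Hop Stretch

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every $n$-vertex graph has, for every hop bound, an oblivious routing with congestion ratio $O(\log n)$ and hop stretch $O(\log^2 n)$. The congestion ratio matches Räcke's optimal bound for routing without hop constraints. The best previous bounds were $\tilde O(\log^2 n)$ and $\tilde O(\log^5 n)$, respectively. We also show that the square is necessary: any polylogarithmic congestion ratio forces hop stretch $\Omega(\log^2 n/(\log\log n)^3)$. For congestion ratio $n^{1/k}$ with $1\le k\le\sqrt{\log n}$, the optimal hop stretch is $\Theta(k^2)$. As a consequence, we determine the best competitive ratio for congestion plus dilation, given a target value, up to a factor $O(\log\log n)$.

## 1. Introduction

Let $G=(V,E)$ be an undirected graph on $n\ge2$ vertices, with capacities $c_e>0$ and lengths $a_e\ge0$. Let $h>0$ be a length bound. Hop constraints are the case $a\equiv1$. Paths are simple, and $\log=\log_2$.

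A path is *short* if its length is at most $h$. Two distinct vertices are *close* if a short path joins them. A *routing* $R$ assigns to each ordered close pair $(s,t)$ a distribution on $s$–$t$ paths. Write $\bar R_{st}(f)$ for the probability that this path uses the edge $f$. A *demand* $D$ assigns nonnegative numbers to close pairs, and

$$\operatorname{cong}(R,D)=\max_{f\in E}\frac1{c_f}\sum_{s,t}D_{st}\bar R_{st}(f).$$

Let $\operatorname{opt}_h(D)$ be the least congestion of $D$ over routings that use only short paths. We call $R$ an **$(\alpha,\beta)$-routing** if all its paths have length at most $\beta h$ and

$$\operatorname{cong}(R,D)\le\alpha\cdot\operatorname{opt}_h(D)\quad\text{for every demand }D.$$

Here $\alpha$ is the *congestion ratio* and $\beta$ is the *stretch*.

### Previous results

Without a length constraint, Räcke [R08] achieved $\alpha=O(\log n)$. This is optimal already on grids [MMVW97, BL99]. His paths can be very long, however, and packet delivery time is governed by congestion plus dilation [LMR94].

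Ghaffari, Haeupler and Zuzic [GHZ21] first made both $\alpha$ and $\beta$ polylogarithmic, using the hop-constrained tree embeddings of [HHZ21]. Filtser [F21] improved the worst-case distortion and the hop stretch of these embeddings. He left their expected distortion as an open problem, because that is the parameter oblivious routing needs. The recent paper [TB26] improves the expected distortion and obtains the best routing bounds that I know of.

| | Congestion ratio | Hop stretch | Capacities |
|---|---|---|---|
| [R08] | $O(\log n)$ | unbounded | arbitrary |
| [GHZ21] | $O(\log^2n\,\log^2(h\log n))$ | $O(\log^7n)$ | polynomial |
| [TB26, Corollary 3] | $\tilde O(\log^2n)$ | $\tilde O(\log^5n)$ | polynomial |
| **Theorem 1** | $O(\log n)$ | $O(\log^2n)$ | arbitrary |
| **Theorem 2** | any $\operatorname{polylog}n$ | must be $\tilde\Omega(\log^2n)$ | unit |

I know of no earlier superlogarithmic lower bound on the hop stretch.

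### New results

**Theorem 1 (upper bound).** Let $B\ge2$ be real and let $k=\lceil\log_Bn\rceil$. For arbitrary capacities, lengths and $h$, there is an $(\alpha,\beta)$-routing with

$$\alpha=22B^{13}(1+2\ln n),\qquad \beta=4(k+1)(k+5).$$

An $(\alpha,2\beta)$-routing can be computed in polynomial time.

**Theorem 2 (lower bound).** Let $n\ge4$, $\log n\le\alpha\le n$ and $k=\log n/\log\alpha$. There is a simple $n$-vertex graph with unit capacities and unit lengths, and a hop bound $h$, for which every $(\alpha,\beta)$-routing has

$$\beta=\Omega\!\left(\frac{k^2}{\log(2+k/\log\alpha)}\right).$$

This holds even if all demands go to one fixed sink.

**Corollary 3 (the trade-off).** For large $n$, the best stretch achievable on all $n$-vertex instances satisfies the following bounds.

| Congestion ratio $\alpha$ | Upper bound | Lower bound |
|---|---|---|
| $C\log n$, $C$ a large constant | $O(\log^2n)$ | $\Omega(\log^2n/(\log\log n)^3)$ |
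| $\log^cn$, fixed $c>1$ | $O(\log^2n/(\log\log n)^2)$ | $\Omega(\log^2n/(\log\log n)^3)$ |
| $n^{1/k}$, $1\le k\le\sqrt{\log n}$ | $O(k^2)$ | $\Omega(k^2)$ |

Theorem 2 also shows that hop stretch $O(\log n)$ forces congestion ratio $2^{\Omega(\sqrt{\log n})}$. Thus routing behaves differently from distances, for which hop stretch $\tilde O(\log n)$ suffices [F21].

The *dilation* of a routed demand is the largest number of hops on a path that it uses. To compete in congestion plus dilation, an oblivious routing must be given an estimate of the optimum [GHZ21]. Call $R$ *$\sigma$-competitive for target $T$* if every demand that can be routed with congestion plus dilation at most $T$ is routed by $R$ with congestion plus dilation at most $\sigma T$.

**Corollary 4 (congestion plus dilation).** The best $\sigma$ achievable for all $n$-vertex graphs and all targets satisfies

$$\Omega\!\left(\frac{\log^2n}{(\log\log n)^3}\right)\le\sigma\le O\!\left(\frac{\log^2n}{(\log\log n)^2}\right).$$

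So this objective is strictly harder than congestion alone. The remaining $\log\log n$ factors in Corollaries 3 and 4 are left open.

### Ideas and credit

The upper bound uses no trees. A packet passes through random intermediate vertices at growing scales, an idea that goes back to [VB81, MMVW97] and is also used in $\ell_1$-oblivious routing [RGHZL22]. We use Räcke's duality between congestion and edge costs, the random radii and telescoping logarithms of [CKR04, FRT04], and exponential weights as in [MPX13].

The main point is to treat cost and length differently. Crossing an edge changes our distributions *additively* according to its cost and *multiplicatively* according to its length, as in approximate differential privacy. Along a short path, the multiplicative changes amount to a bounded factor. So no vertex has to be discarded, as it must be in hop-constrained tree embeddings.

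The lower bound averages over demands tailored to individual edges, as in the directed lower bound of [ACFKR04]. It uses a new network with many levels. An oblivious routing must take a long detour at each level, while each hard demand can be served with a single detour step.

## 2. The upper bound

Scale the lengths so that $h=1$, and let $B,k,\alpha,\beta$ be as in Theorem 1. Inequalities between vectors or measures are coordinatewise.

**Proposition 5.** For every cost vector $\ell\in\mathbb R_{>0}^E$ there are a routing $R$ with paths of length at most $\beta$, and vectors $\Lambda_e\in\mathbb R_{\ge0}^E$ for $e\in E$, such that

$$\bar R_{st}\le\sum_{e\in P}\Lambda_e\quad\text{for every short $s$–$t$ path }P,\tag{1}$$

$$\langle\ell,\Lambda_e\rangle\le\alpha\,\ell_e\quad\text{for every }e\in E.\tag{2}$$

Sections 2.1–2.3 prove the proposition. Throughout, "cost" refers to $\ell$ and "length" refers to $a$.

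### 2.1 The distributions

For $\rho\ge0$ define

$$w_\rho(v,u)=\max\{B^{-a(Q)}: Q\text{ is a $v$–$u$ walk of cost at most }\rho\},$$

with value $0$ if there is no such walk. Put

$$Z_\rho(v)=\sum_uw_\rho(v,u),\qquad p_\rho^v(u)=\frac{w_\rho(v,u)}{Z_\rho(v)}.$$

Both $w_\rho$ and $Z_\rho$ are nondecreasing in $\rho$, and $1\le Z_\rho(v)\le n$.

For an oriented edge $e=(x,y)$, define a measure on $V$ and its total mass by

$$\varepsilon_\rho^e=\big(p_\rho^x-B^{2a_e}p_\rho^y\big)_+,\qquad \delta_\rho(e)=\sum_u\varepsilon_\rho^e(u)\le1.$$

**Lemma 6.** We have $\int_0^\infty\delta_\rho(e)\,d\rho\le(1+2\ln n)\ell_e$. Moreover, $\delta_\rho(e)=0$ for all sufficiently large $\rho$.

*Proof.* Let $\rho\ge\ell_e$. Prepending the edge $e$ to a walk shows that

$$w_\rho(y,u)\ge B^{-a_e}w_{\rho-\ell_e}(x,u),\qquad Z_\rho(y)\le B^{a_e}Z_{\rho+\ell_e}(x).$$

Hence $B^{2a_e}p_\rho^y(u)$ is at least $w_{\rho-\ell_e}(x,u)/Z_{\rho+\ell_e}(x)$. By monotonicity, so is $p_\rho^x(u)$. Therefore

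$$\delta_\rho(e)\le1-\frac{Z_{\rho-\ell_e}(x)}{Z_{\rho+\ell_e}(x)}\le\ln Z_{\rho+\ell_e}(x)-\ln Z_{\rho-\ell_e}(x).$$

The right side vanishes for large $\rho$, because $Z_\rho$ is constant once $\rho\ge\sum_f\ell_f$. Its integral over $[\ell_e,\infty)$ telescopes to at most $2\ell_e\ln n$. The interval $[0,\ell_e]$ contributes at most $\ell_e$. ∎

Choose $\theta$ uniformly in $[0,1)$, and let $\rho_i=2^{i+\theta}$ for $i\in\mathbb Z$. From now on, a subscript $i$ stands for $\rho_i$. By Lemma 6,

$$\mathbb E_\theta\sum_{i\in\mathbb Z}\rho_i\delta_i(e)=\frac1{\ln2}\int_0^\infty\delta_\rho(e)\,d\rho\le\frac{1+2\ln n}{\ln 2}\,\ell_e.\tag{3}$$

We construct $R$ and $\Lambda$ for a fixed $\theta$ and average at the end.

### 2.2 The routing

Call $u$ *$i$-good for $v$* if $w_i(v,u)\ge B^{-k-5}$. In that case some $v$–$u$ walk has length at most $k+5$ and cost at most $\rho_i$, and $u$ remains good for $v$ at all later scales. The vertices that are not $i$-good for $v$ have $p_i^v$-mass at most $nB^{-k-5}\le B^{-5}$.

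For each $i,u,u'$, fix a $u$–$u'$ path of length at most $2(k+5)$ and cost at most $3\rho_i$, if one exists. Call it the *$i$-leg* from $u$ to $u'$. It exists whenever $u$ is $i$-good and $u'$ is $(i+1)$-good for a common vertex.

Fix a close pair $(s,t)$, and define the overlap

$$\omega_i=\sum_u\min\{p_i^s(u),p_i^t(u)\}.$$

Let $P$ be any short path, oriented from $s$ to $t$. Iterating $p_i^x\le B^{2a_e}p_i^y+\varepsilon_i^e$ along $P$ gives

$$p_i^s\le B^2\Big(p_i^t+\sum_{e\in P}\varepsilon_i^e\Big).$$

This remains true with $\min\{p_i^s,p_i^t\}$ in place of $p_i^t$. Summing over the vertices, we get

$$\omega_i+\sum_{e\in P}\delta_i(e)\ge B^{-2}.\tag{4}$$

Fix $i_0$ with $\rho_{i_0}<\min_e\ell_e$. For $i\le i_0$, each $p_i^v$ is the point mass at $v$, so $\omega_i=0$. For large $i$, Lemma 6 and (4) give $\omega_i\ge B^{-2}$. So there is a least $I$ with $\omega_I\ge B^{-3}$, and $I>i_0$. The scale $I$ is symmetric in $s,t$ and does not depend on $P$. Since $B\ge2$, (4) implies

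$$\sum_{e\in P}\delta_i(e)\ge B^{-3}\quad\text{for all $i<I$ and all short $s$–$t$ paths }P.\tag{5}$$

The route from $s$ to $t$ is sampled as follows. All draws are independent.

1. Draw a meeting point $U_I$ with probability proportional to $\min\{p_I^s,p_I^t\}$, restricted to vertices that are $I$-good for both $s$ and $t$. The restricted measure has mass at least $B^{-3}-2B^{-5}\ge B^{-4}$.
2. Set $U_{i_0}=s$. For $i_0<i<I$, set $U_i=U_{i-1}$ if $\lfloor\log_BZ_i(s)\rfloor=\lfloor\log_BZ_{i-1}(s)\rfloor$. Otherwise draw $U_i$ from $p_i^s$, conditioned on being $i$-good for $s$.
3. For each $i_0\le i<I$ such that $U_{i+1}$ was newly drawn (including $i=I-1$), traverse the $i$-leg from $U_i$ to $U_{i+1}$. This gives a walk from $s$ to $U_I$.
4. Build a walk from $t$ to the same $U_I$ in the same way. Join the two walks and delete cycles.

Each $U_i$ is $i$-good for $s$, so the legs exist. The integer $\lfloor\log_BZ_i(s)\rfloor$ is nondecreasing in $i$ and lies in $[0,k]$. Hence each side uses at most $k+1$ legs, and the route has length at most $4(k+1)(k+5)=\beta$.

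We also need pointwise bounds on the laws of the $U_i$. The law of $U_I$ is at most $B^4p_I^s$, and at most $B^4p_I^t$. For $i<I$, let $j\le i$ be the last scale at which a vertex was drawn, or $j=i_0$ if there is none. Then $Z_i(s)\le BZ_j(s)$ and $w_j\le w_i$, so

$$\operatorname{law}(U_i)\le2p_j^s\le2Bp_i^s\le B^2p_i^s.\tag{6}$$

### 2.3 Charging the routing to short paths

Let $\chi_i(u,u')\in\{0,1\}^E$ be the indicator vector of the $i$-leg from $u$ to $u'$, or zero if that leg does not exist. For measures $\mu,\mu'$ on $V$, put

$$\Phi_i(\mu,\mu')=\sum_{u,u'}\mu(u)\mu'(u')\chi_i(u,u').$$

This map is bilinear and monotone, and $\langle\ell,\Phi_i(\mu,\mu')\rangle\le3\rho_i\,\mu(V)\mu'(V)$. For a vertex $v$ and an oriented edge $e=(x,y)$, define

$$F_i^v=\Phi_i(p_i^v,p_{i+1}^v),\qquad N_i^e=\Phi_i(\varepsilon_i^e,p_{i+1}^x)+\Phi_i(p_i^x,\varepsilon_{i+1}^e),$$

$$M_e=\sum_{i\in\mathbb Z}\big(\delta_i(e)F_i^x+N_i^e\big).$$

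None of these vectors depends on the pair $(s,t)$. The series converges, since

$$\langle\ell,M_e\rangle\le\sum_i3\rho_i\big(2\delta_i(e)+\delta_{i+1}(e)\big)=\frac{15}2\sum_i\rho_i\delta_i(e).\tag{7}$$

The scales at which new vertices are drawn are deterministic, and a newly drawn $U_{i+1}$ is independent of $U_i$. By the pointwise bounds above, the expected load vector of the walk from $s$ to $U_I$ is at most

$$B^6\sum_{i_0\le i<I}F_i^s.\tag{8}$$

Next we compare $F_i$ across an edge $e=(x,y)$. Let $\mu_i=p_i^x-\varepsilon_i^e=\min\{p_i^x,B^{2a_e}p_i^y\}$. Then

$$F_i^x=\Phi_i(\mu_i,\mu_{i+1})+\Phi_i(\mu_i,\varepsilon_{i+1}^e)+\Phi_i(\varepsilon_i^e,p_{i+1}^x)\le B^{4a_e}F_i^y+N_i^e.$$

Iterating this along a short $s$–$t$ path $P$ shows that, for *every* vertex $x$ of $P$,

$$F_i^s\le B^4\Big(F_i^x+\sum_{e\in P}N_i^e\Big).$$

For $i<I$, average this inequality over the tails $x$ of the edges $e\in P$, with weights proportional to $\delta_i(e)$. By (5), the weight of $e$ is at most $B^3\delta_i(e)$. Thus

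$$F_i^s\le B^7\sum_{e=(x,y)\in P}\big(\delta_i(e)F_i^x+N_i^e\big).$$

Consequently, (8) is at most $B^{13}\sum_{e\in P}M_e$. The same argument applies to the walk from $t$, with $P$ reversed. Deleting cycles only lowers loads, so (1) holds with

$$\Lambda_{\{x,y\}}=B^{13}\big(M_{(x,y)}+M_{(y,x)}\big).$$

Finally, average $R$ and $\Lambda$ over $\theta$. This preserves (1). Inequality (2) follows from (3), (7) and $15/\ln2<22$. This proves Proposition 5. ∎

### 2.4 Proof of Theorem 1

Consider all pairs $(R,\Lambda)$ such that $R$ uses paths of length at most $\beta$, $\Lambda\ge0$, and (1) holds. They form a nonempty polyhedron. Hence so does

$$\mathcal K=\Big\{y\in\mathbb R^E:\ y\ge\sum_ec_e\Lambda_e\text{ for some such pair}\Big\}\subseteq\mathbb R^E_{\ge0}.$$

Suppose that $\alpha c\notin\mathcal K$. Then some $\ell$ satisfies $\langle\ell,\alpha c\rangle<\inf_{y\in\mathcal K}\langle\ell,y\rangle$. Since $\mathcal K$ is closed upward, $\ell\ge0$. Adding a small constant to all coordinates of $\ell$ does not decrease the infimum, so we may assume that $\ell>0$. But Proposition 5 gives a pair with $\langle\ell,\sum_ec_e\Lambda_e\rangle\le\alpha\langle\ell,c\rangle$, a contradiction. Thus some pair satisfies

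$$\sum_ec_e\Lambda_e\le\alpha c.\tag{9}$$

Let $D$ be any demand, and let $(x_P)$ be an optimal flow for $D$ on short paths. By (1) and (9),

$$\sum_{s,t}D_{st}\bar R_{st}\le\sum_Px_P\sum_{e\in P}\Lambda_e\le\operatorname{opt}_h(D)\sum_ec_e\Lambda_e\le\alpha\operatorname{opt}_h(D)\,c.$$

So $R$ is an $(\alpha,\beta)$-routing.

**Computation.** We use linear programming, as in [ACFKR04]. Replace the lengths by $a'_e=\lfloor na_e/h\rfloor+1$ and the bound by $h'=2n$. Short paths remain short, and a path of new length at most $\beta h'$ has old length at most $2\beta h$. It therefore suffices to solve the rounded instance.

Represent each $R_{st}$ as a unit flow in the acyclic time-expanded network with times $0,\dots,\beta h'$. Minimize $\alpha$ subject to (1), (9) and $\Lambda\ge0$. For fixed $s,t$ and a coordinate $f$, separating (1) means finding a cheapest path of length at most $h'$ under the nonnegative costs $\Lambda_e(f)$. Dynamic programming does this. So the ellipsoid method solves the program in polynomial time, and routes can be sampled from the resulting flows, deleting cycles. ∎

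## 3. The lower bound

A vertex of our network consists of a state with many coordinates and a sequence of $L$ pointers. Each pointer freezes some coordinates of the state, and pointer $i$ can be changed only by an edge of level $i$.

Before a packet goes beyond level $i$, it must move far in many of the coordinates that its $i$-th pointer froze. Otherwise the edge it uses can be overloaded. But these coordinates cannot move until the packet has used level $i$. So the packet pays separately at each level.

### 3.1 Two ingredients

The first ingredient is the graph in which each coordinate takes its values. In this graph, a small excess of mass on any large ball can be removed in a single step.

**Lemma 7.** There are absolute integer constants $u_0\ge4$ and $C\ge1$ with the following property. For an integer $u\ge u_0$, put

$$r=u\lfloor\tfrac12\log u\rfloor,\qquad\gamma=\frac1{Cu}.$$

There is a graph $X$ on at most $3u^2$ vertices such that each $y\in X$ has a nonnegative matrix $T_y(x,x')$ satisfying:

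- $T_y(x,x')=0$ unless $x,x'$ are equal or adjacent;
- all column sums are $1$;
- the row sum $g_y(x)$ equals $1+\gamma$ if $d_X(x,y)\le r$, and is at least $1-\gamma/1024$ otherwise.

*Proof.* We use the standard existence of cubic expanders [B88]. There is $\eta>0$ such that, for all large $u$, some cubic graph $Y$ on $2u$ vertices has at least $\eta|A|$ edges leaving each set $A$ of at most $u$ vertices. Obtain $X$ by replacing every edge of $Y$ by a path of $u$ edges. Then $|X|=3u^2-u$.

The ball $S$ of radius $r$ around $y$ meets $O(2^{r/u})=O(\sqrt u)$ of these paths. So $|S|=O(u^{3/2})$, which is at most $|X|/1025$ for large $u$. Define $b=\gamma$ on $S$ and $b=-\gamma|S|/(|X|-|S|)\ge-\gamma/1024$ elsewhere. Then $b$ sums to zero. Put $g_y=1+b$.

We construct a flow with net outflow $b(x)$ at each $x$. First move the signed excess of the interior vertices of each path to one end of that path. This uses flow at most $u\gamma$ per edge, and leaves an excess of absolute value at most $3u\gamma$ at each vertex of $Y$. By expansion and the max-flow min-cut theorem, these excesses can be balanced with flow at most $3u\gamma/\eta$ per edge. The total on any edge is at most $(1+3/\eta)/C$, which is at most $1/6$ for large $C$.

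Each vertex $x$ therefore sends out at most $1/2\le g_y(x)$. For $x\ne x'$, let $T_y(x,x')$ be the flow from $x$ to $x'$. Let $T_y(x,x)$ be $g_y(x)$ minus the total flow leaving $x$. The row sums are $g_y$, and the column sums are $g_y-b=1$. ∎

Fix integers $u\ge u_0$ and $m,p\ge1$, and set

$$\lambda=mp,\qquad K=2^\lambda,\qquad L=mu,\qquad W=512\,C\lambda u.$$

There are $mW$ *coordinates*, divided into $m$ *blocks* of size $W$.

- A *pointer* picks $p$ coordinates from each block, with repetitions allowed.
- A pointer *fits* a set $N$ of coordinates if, in at least $m/2$ blocks, all its picks lie in $N$.
- A set $N$ is *thin* if it contains at most $W/64$ coordinates of each block.

**Lemma 8.** There is a list $J$ of $6KmW$ pointers such that each thin set is fitted by at most $|J|/K$ of them.

*Proof.* A uniformly random pointer fits a given thin set with probability at most

$$2^m\,64^{-pm/2}\le2^{-2\lambda}\le\frac1{2K}.$$

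Choose the pointers of $J$ independently. By the Chernoff bound, more than $|J|/K$ of them fit the given set with probability at most $e^{-|J|/(6K)}=e^{-mW}$. Take a union bound over the at most $2^{mW}$ thin sets. ∎

Different entries of $J$ are treated as distinct pointers.

### 3.2 The network

We first allow nonuniform capacities and lengths. The vertices are a sink $t$ and the set

$$\Omega=X^{mW}\times J^L.$$

For a vertex $(z;j)=(z;j_1,\dots,j_L)$, call $z$ its *state*. A coordinate is *frozen* at this vertex if one of $j_1,\dots,j_L$ picks it. There are three kinds of edges.

- **Moves** have length $L$ and capacity $1$. A move joins $(z;j)$ and $(z';j)$ if $z\ne z'$, they differ only in unfrozen coordinates of a single block, and $d_X(z_\xi,z'_\xi)\le1$ for every coordinate $\xi$.
- **Edges of level $i$**, for $1\le i\le L$, have length $1$ and capacity $2K^{-i}/|J|$. They join vertices that differ only in the $i$-th pointer.
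- **Edges of level $L+1$** have length $1$ and capacity $K^{-L-1}$. They join each vertex of $\Omega$ to $t$.

The edges of each level $i$ have total capacity at most $|\Omega|K^{-i}$. Set $h=2L+1$, which allows one move and one edge of each level.

For $\psi:\Omega\to\mathbb R_{\ge0}$, let $A_i\psi$ be the average of $\psi$ over the first $i$ pointers, with $A_0\psi=\psi$.

**Lemma 9.** Suppose that $A_{q-1}\psi\le K^{-q}$ for $q=1,\dots,L+1$. Then the supply $\psi$ can be routed to $t$ within the capacities, using no moves and at most one edge of each level per path.

*Proof.* Resample $j_1,\dots,j_L$ uniformly, in this order, and then go to $t$. Just before stage $q$, the mass is distributed as $A_{q-1}\psi$. So an edge of level $q\le L$ carries at most $K^{-q}/|J|$ in each direction, and an edge of level $L+1$ carries at most $K^{-L-1}$. ∎

### 3.3 The hard demands

For states $z,y$, let $N(z,y)=\{\xi:d_X(z_\xi,y_\xi)\le r\}$. For $1\le i\le L$ and a vertex $o=(y;j^*)\in\Omega$, define

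$$S(i,o)=\big\{(z;j)\in\Omega:\ j_i\text{ fits }N(z,y),\ \text{ and }j_q=j_q^*\text{ for all }q>i\big\}.$$

**Lemma 10.** The demand that sends $K^{-i}$ units from each vertex of $S(i,o)$ to $t$ has $\operatorname{opt}_h\le m+1$.

*Proof.* Let $\pi(z;j)$ be the indicator that $j_q=j_q^*$ for all $q>i$. Any supply $\psi$ with

$$\psi\le K^{-i}\quad\text{and}\quad A_i\psi\le K^{-i-1}\pi\tag{10}$$

satisfies the hypothesis of Lemma 9. This is immediate for $q\le i$. For $q\ge i+1$, we have $A_{q-1}\psi\le K^{-i-1}|J|^{-(q-1-i)}\le K^{-q}$.

Split $S(i,o)$ into $m+1$ classes. A vertex $(z;j)$ is in class $0$ if $N(z,y)$ is thin. Otherwise it is in class $b$, where $b$ is the first block containing more than $W/64$ coordinates of $N(z,y)$. It suffices to route each class on short paths with congestion at most $1$.

The supply of class $0$ satisfies (10) by Lemma 8.

Now consider a class $b\ge1$. For a pointer sequence $j$, let $\Xi_j$ be the set of unfrozen coordinates of block $b$. At most $pL=\lambda u\le W/128$ coordinates of this block are frozen. So, for $(z;j)$ in class $b$, at least $W/128$ coordinates of $\Xi_j$ belong to $N(z,y)$. Using $\ln(1+\gamma)\ge\gamma/2$ and $\ln(1-\gamma/1024)\ge-\gamma/512$, we obtain

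$$\prod_{\xi\in\Xi_j}g_{y_\xi}(z_\xi)\ge\exp\Big(\frac{W\gamma}{256}-\frac{W\gamma}{512}\Big)=e^\lambda\ge K.\tag{11}$$

Consider the following transport. From every $(z;j)$ with $\pi(z;j)=1$, and for every $z'$ that agrees with $z$ outside $\Xi_j$, send to $(z';j)$ the amount

$$K^{-i-1}\prod_{\xi\in\Xi_j}T_{y_\xi}(z_\xi,z'_\xi).$$

Each nonzero shipment either stays in place or uses a single move. Since the column sums are $1$, the arriving supply is exactly $K^{-i-1}\pi$. By (11), each vertex of class $b$ ships at least $K^{-i}$ in total.

Reduce the shipments so that each vertex of class $b$ ships exactly $K^{-i}$ and all other vertices ship nothing. Each move then carries at most $2K^{-i}\le1$. The arriving supply satisfies (10), so Lemma 9 routes it on to $t$. All the resulting paths are short. ∎

**Lemma 11.** Let $Q$ be a path from $v\in\Omega$ to $t$ with at most $Lmr/2$ moves. Then, for some $1\le i\le L$, the path $Q$ contains an edge of level $i+1$ with an endpoint $o\in\Omega$ such that $v\in S(i,o)$.

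*Proof.* Write $v=(z;j)$. For $1\le i\le L+1$, let $f_i$ be the first edge of $Q$ of level at least $i$, and let $o_i$ be the vertex at which $Q$ enters $f_i$. These exist because the last edge of $Q$ has level $L+1$. The vertices $o_1,\dots,o_{L+1}$ occur in this order, possibly with repetitions.

Up to $o_i$, the pointers $j_i,\dots,j_L$ do not change. In particular, for $i\le L$, the coordinates picked by $j_i$ stay frozen up to $o_i$. So the state at $o_i$ agrees with $z$ on these coordinates.

By averaging, some $i\le L$ has at most $mr/2$ moves between $o_i$ and $o_{i+1}$. Take the largest such $i$. Then $f_{i+1}$ has level exactly $i+1$. Otherwise we would have $i<L$ and $o_{i+1}=o_{i+2}$, contradicting maximality.

Let $y$ be the state at $o_{i+1}$. Each move changes only one block, so at least $m/2$ blocks receive at most $r$ moves between $o_i$ and $o_{i+1}$. In these blocks, all picks of $j_i$ lie in $N(z,y)$. Thus $j_i$ fits $N(z,y)$. The pointers of $o_{i+1}$ with index greater than $i$ are those of $v$, so $v\in S(i,o_{i+1})$. ∎

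**Proposition 12.** Every $(\alpha,\beta)$-routing of this network with $\beta\le m^2u^2(\log u)/24$ has

$$\alpha\ge\frac{2^\lambda}{4m^2u}.$$

*Proof.* We have $\beta\le Lmr/6$ and $h\le3L$. Each move has length $L$, so every route has at most $Lmr/2$ moves.

Let $f$ be an edge of level $i+1$, and let $o\in\Omega$ be an endpoint of $f$. Applying the congestion guarantee at $f$ to the demand of Lemma 10 gives

$$\sum_{v\in S(i,o)}\bar R_{vt}(f)\le\alpha(m+1)K^ic_f.$$

Sum this over all $1\le i\le L$, all edges $f$ of level $i+1$, and the at most two choices of $o$. By Lemma 11, each $v\in\Omega$ contributes at least $1$ to the left side. Hence

$$|\Omega|\le\sum_{i=1}^L2\alpha(m+1)K^i\cdot|\Omega|K^{-i-1}\le\frac{4\alpha mL}{K}\,|\Omega|.$$

Since $K=2^\lambda$ and $L=mu$, the claim follows. ∎

### 3.4 Proof of Theorem 2

**Unit capacities and lengths.** Let $M=K^{L+1}|J|$, so that each $Mc_e$ is an integer. Replace each edge $e$ by $Mc_e$ internally disjoint paths of $2a_e$ unit edges, and use the hop bound $2h$. The new graph is simple.

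Spreading flow evenly over the replacement paths divides its congestion by $M$. Conversely, a path between original vertices projects to a path of half its length, and projecting multiplies congestion by at most $M$. So an $(\alpha,\beta)$-routing of the new graph projects to one of the original network, and Proposition 12 applies to the new graph.

The new graph has $O(|\Omega|^2LM)$ vertices. Since $m\le\lambda$, we have $\log|J|=O(\lambda+\log u)$. The logarithm of the number of vertices is therefore

$$O(mW\log u+L\log|J|+L\lambda)\le C_1\lambda\,mu\log u$$

for an absolute constant $C_1\ge1$.

**Choice of parameters.** Given $n$ and $\alpha$, put

$$\lambda_0=\lceil6\log\alpha\rceil,\qquad x=\frac{\log n}{2C_1\lambda_0}=\Theta(k).$$

If $x<u_0\log u_0$, then $k=O(1)$. In that case a star with $h=1$, which forces $\beta\ge1$, proves the theorem.

Otherwise, choose the parameters as follows.

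- Let $m=\min\{\lambda_0,\lfloor x/(u_0\log u_0)\rfloor\}$.
- Let $u$ be the largest integer with $mu\log u\le x$. Then $u\ge u_0$ and $mu\log u=\Theta(k)$.
- Let $p=\lceil\lambda_0/m\rceil$. Then $\lambda_0\le\lambda\le2\lambda_0$.

The graph has at most $2^{2C_1\lambda_0x}=n$ vertices. Attach leaves to $t$ until it has exactly $n$. Since $m^2u\le x^2\le\log^2n\le\alpha^2$ and $\alpha\ge2$,

$$\frac{2^\lambda}{4m^2u}\ge\frac{\alpha^4}{4}>\alpha.$$

By Proposition 12, every $(\alpha,\beta)$-routing has

$$\beta>\frac{m^2u^2\log u}{24}=\Omega\!\left(\frac{k^2}{\log u}\right).$$

If $m<\lambda_0$, then $u=O(1)$. If $m=\lambda_0$, then $u\le x/\lambda_0\le k/\log\alpha$. In both cases $\log u=O(\log(2+k/\log\alpha))$. All the demands we used go to $t$. ∎

## 4. Proofs of the corollaries

*Proof of Corollary 3.* The lower bounds follow by substitution in Theorem 2. In the last row, $k\le\log\alpha$, so the denominator is bounded by a constant.

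For the first upper bound, take $B=2$ in Theorem 1. For the other two, define $B$ by $22B^{13}(1+2\ln n)=\alpha$. For large $n$ we have $B\ge2$ and $\log B=\Omega(\log\alpha)$. Hence the stretch is $O((\log n/\log\alpha)^2)$. ∎

*Proof of Corollary 4.* An $(\alpha,\beta)$-routing for hop bound $T$ is $(\alpha+\beta)$-competitive for target $T$. Taking $\alpha=\log^{3/2}n$ in Corollary 3 gives the upper bound.

For the lower bound, take the graph and hop bound $h$ from Theorem 2 with $\alpha=2\log^2n$. Let $R$ be $\sigma$-competitive for target $2h$. Any nonzero demand can be scaled so that $\operatorname{opt}_h=h$, and it can then be routed with congestion plus dilation at most $2h$. It follows that $R$ is a $(2\sigma,2\sigma)$-routing for hop bound $h$. So either $\sigma>\log^2n$, or Theorem 2 gives $\sigma=\Omega(\log^2n/(\log\log n)^3)$. ∎
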